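\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\db}{\partial_{\bar k}}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\D}{\mathcal D}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}\smallskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\numberwithin{equation}{section}

\begin{document}
\title[Global linearization of the KPII flow]{On the global linearization of the KPII flow in the critical space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
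We study the KPII equation on $\R^2$ with real data of arbitrary size in the scale invariant space $\dot H^{-1/2,0}(\R^2)$. We prove that a real analytic symplectic diffeomorphism of this space, bi-Lipschitz on bounded sets, conjugates the flow to the linear flow, and that every solution scatters in the critical norm. It follows that the dependence on the data is Lipschitz uniformly in time, and that higher derivatives of smooth solutions stay bounded for all time.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the initial value problem (IVP) for the Kadomtsev--Petviashvili II (KPII) equation,
\begin{equation}\label{KP}
\begin{cases}
\p_tu+\p_x^3u+3\p_x^{-1}\p_y^2u-6u\,\p_xu=0,\qquad (x,y)\in\R^2,\ t\in\R,\\
u(x,y,0)=u_0(x,y),
\end{cases}
\end{equation}
where $u$ is real valued and $\p_x^{-1}$ is the Fourier multiplier $1/(i\xi)$. The equation was introduced in \cite{KP} to describe long waves with a weak transverse dependence. The values of the constants can be changed by rescaling. The linear part generates the group $V(t)$ with symbol $e^{it(\xi^3-3\eta^2/\xi)}$.

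The scaling $u\mapsto\lambda^2u(\lambda x,\lambda^2y,\lambda^3t)$ and the Galilean transformations preserve the norm of
\begin{equation*}
X=\dot H^{-\frac12,0}(\R^2;\R),\qquad \|f\|_X^2=\int|\xi|^{-1}|\widehat f(\xi,\eta)|^2\,d\xi\, d\eta .
\end{equation*}
This is also the natural domain of the symplectic form of the equation,
$$\sigma(f,g)=\int(\p_x^{-1}f)\,g\,dx\,dy.$$
Our aim is to describe, for all time, every solution with data in $X$.

We first recall what is known. Bourgain \cite{B} proved global well-posedness in $L^2$. The local theory was extended to $H^{s,0}$, $s>-1/2$, by Hadac \cite{H}, and the global theory to $s>-1/14$ by Isaza and Mej\'ia \cite{IM}. Hadac, Herr and Koch reached the critical space.

\begin{TA}[\cite{HHK}]
Every point of $X$ has a neighborhood $\mathcal O$ for which there is $T>0$ with the following property. For $u_0\in\mathcal O$ the IVP \eqref{KP} has a unique solution in a class $\dot Z^{-1/2}([-T,T])\subset C([-T,T];X)$, and this solution depends continuously on $u_0$. If $\|u_0\|_X$ is small enough, the solution is global and $V(-t)u(t)$ converges in $X$ as $t\to\pm\infty$.
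\end{TA}

By a \emph{global solution} we mean a function $u\in C(\R;X)$ which agrees, near each time $t_0$, with the solution of Theorem A issuing from $u(t_0)$. It is determined by $u(0)$.

The KPII equation has no localized solitary waves \cite{dBS}, so one expects the smallness in Theorem A to be unnecessary; see the discussion in \cite{KS}. The equation is integrable \cite{ABF}, but the classical rigorous theory of its scattering transform requires small, smooth and decaying data \cite{W}; see \cite{Ki} for the resulting asymptotics. Grinevich and Novikov \cite{GN} and Grinevich \cite{G} showed that reality removes the smallness from parts of this theory. Very recently Chen \cite{C} proved that real solutions with localized data are asymptotically linear whatever their size, and that square integrability alone does not suffice for this.

Our result assumes nothing beyond the finiteness of the critical norm.

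\begin{theorem}\label{th.1}
There is a bijection $\Omega:X\to X$ with the following properties.

{\rm(a)} For every $u_0\in X$ the IVP \eqref{KP} has a global solution, given by
\begin{equation*}
u(t)=\Omega\big(V(t)u_\infty\big),\qquad u_\infty=\Omega^{-1}(u_0).
\end{equation*}

{\rm(b)} This solution satisfies
\begin{equation*}
\lim_{t\to\pm\infty}\|u(t)-V(t)u_\infty\|_X=0 .
\end{equation*}

{\rm(c)} The maps $\Omega$ and $\Omega^{-1}$ are real analytic, are Lipschitz on bounded sets, and preserve $\sigma$. Moreover $\Omega(0)=0$ and, for an absolute constant $c$,
\begin{equation}\label{bound}
\|u_\infty\|_X\le c\,\|u_0\|_X\,e^{c\|u_0\|_X^2}.
\end{equation}
\end{theorem}

\begin{remark}
Elements of $X$ need not be locally square integrable, and they need not belong to any weighted space. On the other hand, membership in $X$ is a restriction at $\xi=0$: a Schwartz function lies in $X$ only if $\int u_0\,dx\equiv0$. Theorem \ref{th.1} says nothing about localized data which violate this restriction.
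\end{remark}

Since $V(t)$ is an isometry of $X$, parts (a) and (c) give the following stability property.

\begin{corollary}\label{cor.1}
If $u,\tilde u$ are solutions with $\|u_0\|_X,\|\tilde u_0\|_X\le R$, then
\begin{equation*}
\sup_{t\in\R}\|u(t)-\tilde u(t)\|_X\le C(R)\,\|u_0-\tilde u_0\|_X .
\end{equation*}
In particular $\sup_t\|u(t)\|_X\le C(R)\|u_0\|_X$.
\end{corollary}

The polynomial conservation laws of KPII above $L^2$ are not coercive. Nevertheless, derivatives do not grow.

\begin{corollary}\label{cor.2}
Let $n\ge1$ and suppose that $\p^\beta u_0\in X$ for $|\beta|\le n$. This holds, for instance, if $u_0,\p_x^{-1}u_0\in H^n(\R^2)$. Then
\begin{equation*}
\sup_{t\in\R}\Big(\|u(t)\|_{H^{n-1}}+\sum_{|\beta|\le n}\|\p^\beta u(t)\|_X\Big)<\infty .
\end{equation*}
\end{corollary}

\begin{remark}\hskip10pt

{\rm(a)} One of our lemmas uses a device from the work of Isaza, Linares and Ponce \cite{ILP} on the propagation of regularity for KPII, which builds on Kato \cite{K}. They perform energy estimates with a weight that is monotone in one direction and independent of the other. The dispersion then produces a nonnegative flux where the weight increases, and this flux controls more derivatives than the energy. We apply this device to an auxiliary evolution, in which $y$ is the time and the weight depends on an additional variable $z$. The flux through $z=0$ turns out to be exactly the square of the norm of $X$ (Lemma \ref{flux}).

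{\rm(b)} The auxiliary evolution is the defocusing Davey--Stewartson II equation, and we rely on the large data theory of Nachman, Regev and Tataru \cite{NRT} for it; see also Perry \cite{P}. Their nonlinear Plancherel theorem is the model for Theorem \ref{th.1}. The algebraic identities in Steps 1 and 3 below come from the $\bar\p$-dressing method of Zakharov and Manakov \cite{ZM}. The function $\mu$ in Step 5 is related by the Cole--Hopf transformation to the Miura map studied in \cite{KM,Po}.
\end{remark}

Section 2 contains the weighted estimate and the facts we need about the $\bar\p$ equation. Theorem \ref{th.1} and Corollary \ref{cor.2} are proved in Section 3.

\section{Preliminaries}

We use the unitary Fourier transform. The letter $c$ denotes absolute constants, and $C(\cdot)$ denotes nondecreasing functions. We write $X_\C$ for the complexification of $X$. We add a real variable $z$ and set
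$$w=x-iz,\qquad \p_w=\tfrac12(\p_x+i\p_z),\qquad \p_{\bar w}=\tfrac12(\p_x-i\p_z).$$
Norms $\|\cdot\|_p$ are taken over $\R^3_{x,y,z}$.

Consider $\p_yP+i\p_x\p_zP=F$ as an evolution in $y$, and let
$$U(y)=e^{-iy\p_x\p_z},\qquad \K F(y)=\int_{-\infty}^yU(y-y')F(y')\,dy'.$$
The Strichartz estimates \cite{GS} read
\begin{equation}\label{str}
\|U(y)f\|_4\le c\|f\|_{L^2},\qquad \sup_y\|\K F(y)\|_{L^2}+\|\K F\|_4\le c\|F\|_{4/3}.
\end{equation}

\begin{lemma}\label{flux}
Let $F\in L^{4/3}(\R^3)$ and $G\in L^2(\R^3)$. Then $\p_x\K F$ and $\p_x\p_{\bar w}^{-1}G$ are continuous functions of $z$ with values in $X_\C$. Their values $\mathcal TF$ and $\mathcal PG$ at $z=0$ satisfy
\begin{equation*}
\|\mathcal TF\|_X\le c\|F\|_{4/3},\qquad \|\mathcal PG\|_X\le c\|G\|_2 .
\end{equation*}
\end{lemma}

\begin{proof}
In this proof the hat is the Fourier transform in $x$ only. Suppose first that $\widehat F\in C_0^\infty(\{\xi\ne0\})$, and let $P=\K F$. Then $\p_y\widehat P-\xi\,\p_z\widehat P=\widehat F$. Thus $\widehat P$ is smooth, and it has compact support in $(\xi,y)$ when $z$ stays in a bounded set.

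Let $\chi=\chi(z)$ be smooth and nondecreasing from $0$ to $1$, with $\chi'\in C_0^\infty$. Multiplying the equation by $\chi\,\sgn\xi\;\overline{\widehat P}$ and integrating by parts, we find
\begin{equation}\label{weight}
\begin{split}
\frac{d}{dy}\int\chi\,\sgn\xi\,|\widehat P|^2\,d\xi\,dz&+\int\chi'\,|\xi|\,|\widehat P|^2\,d\xi\,dz\\
&=2\operatorname{Re}\int\chi\,F\;\overline{(\sgn D_x)P}\,dx\,dz .
\end{split}
\end{equation}
Integrate in $y$. Since $\sgn D_x$ is bounded on $L^4$, \eqref{str} gives
\begin{equation*}
\int\chi'(z)\,\|\p_xP(\cdot,\cdot,z)\|_X^2\,dz\le\sup_y\|P(y)\|_{L^2}^2+c\|P\|_4\|F\|_{4/3}\le c\|F\|_{4/3}^2 .
\end{equation*}
Letting $\chi'$ concentrate at a point, we obtain $\sup_z\|\p_xP(\cdot,\cdot,z)\|_X\le c\|F\|_{4/3}$. The assertions for general $F$ follow by density.

For the second function we have the formula
\begin{equation*}
\widehat{\p_x\p_{\bar w}^{-1}G}\,(\xi,y,z)=2|\xi|\int_{s\xi>0}e^{-s\xi}\,\widehat G(\xi,y,z+s)\,ds .
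\end{equation*}
The bound follows from the Cauchy--Schwarz inequality in $s$. Continuity in $z$ follows from the continuity of translations in $L^2$.
\end{proof}

The nonlinearity of the auxiliary equation will be
\begin{equation*}
N(Q)=4i\,Q\,\operatorname{Im}\big(\p_w\p_{\bar w}^{-1}|Q|^2\big).
\end{equation*}
Since $\p_w\p_{\bar w}^{-1}$ is unitary on $L^2_{x,z}$, $N$ is a real cubic polynomial map from $L^4$ to $L^{4/3}$.

\begin{lemma}\label{volterra}
Let $\|Q_1\|_4,\|Q_2\|_4\le M$ and $\mathcal A=\int_0^1dN(Q_2+s(Q_1-Q_2))\,ds$. Then $I-\K\mathcal A$ is invertible on $L^4$, and its inverse has norm at most $C(M)$.
\end{lemma}

\begin{proof}
On a slab $\Sigma=\{y\in J\}$, H\"older's inequality gives
$$\|\mathcal Ah\|_{L^{4/3}(\Sigma)}\le c\big(\|Q_1\|_{L^4(\Sigma)}+\|Q_2\|_{L^4(\Sigma)}\big)^2\|h\|_{L^4(\Sigma)}.$$
Divide $\R$ into at most $c(1+M^4)$ intervals $J$ on which the squared factor is small. By \eqref{str}, the equation $h=f+\K\mathcal Ah$ can be solved by contraction on these intervals, one after the other from left to right.
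\end{proof}

Next we turn to the spectral variable $k=a+ib$. We denote by $\db^{-1}$ the convolution with $1/(\pi k)$. The following lemma is classical \cite{V}.

\begin{lemma}\label{vekua}
Let $q,g$ be smooth and supported in a compact set $K\subset\C$. The equation $\db f-q\bar f=g$ has a unique continuous solution tending to $0$ at infinity. It is smooth, and
$$\|f\|_{L^\infty}\le C_K(\|q\|_{L^\infty})\,\|g\|_{L^\infty}.$$
\end{lemma}

\begin{proof}
Given a solution, put $\Gamma=\db^{-1}(q\bar f/f)$, where the quotient is $0$ at the zeros of $f$. Then $|\Gamma|\le C_K\|q\|_{L^\infty}$ and $e^{-\Gamma}f=\db^{-1}(e^{-\Gamma}g)$. This gives the bound and uniqueness. Existence follows from the Fredholm alternative, because $f\mapsto\db^{-1}(q\bar f)$ is compact on the space of continuous functions vanishing at infinity. Smoothness is elliptic regularity.
\end{proof}

If $q$ and $g$ depend smoothly on parameters, so does $f$. Its derivatives are estimated by applying the lemma to the differentiated equation.

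We parametrize $X$ by the real Hilbert space
$$H=\{r\in L^2(\C):r(\bar k)=\overline{r(k)}\},$$
with norm $\|r\|$. The subspace $\D=H\cap C_0^\infty(\C\setminus\R)$ is dense. Set
\begin{gather*}
\theta=kw+k^2y-4k^3t,\qquad \omega=24a^2b-8b^3,\\
\phi=-2\operatorname{Im}\theta=2(az-bx)-4aby+\omega t .
\end{gather*}
For $r\in H$ write $r^t=e^{it\omega}r$, and define
\begin{equation*}
W[r]=\frac1\pi\int r(k)\,e^{i\phi}\big|_{t=0}\,da\,db,\qquad \cL r=2\,\p_xW[r]\big|_{z=0}.
\end{equation*}
Then $W[r](y)=U(y)W[r](0)$ and $\|W[r](y)\|_{L^2}=\|r\|$.

Under the change of variables $\xi=-2b$, $\eta=-4ab$ we have $d\xi\,d\eta=4|\xi|\,da\,db$ and $\omega=\xi^3-3\eta^2/\xi$. Hence $\widehat{\cL r}(\xi,\eta)=i\sgn\xi\;r(k)$. So $\cL$ maps $H$ onto $X$, and
\begin{equation}\label{L}
\|\cL r\|_X=2\|r\|,\qquad \cL r^t=V(t)\cL r .
\end{equation}

\begin{lemma}\label{decay}
For every $r\in H$, $\|W[r^t]\|_4\to0$ as $t\to\pm\infty$.
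\end{lemma}

\begin{proof}
By \eqref{str} we may assume $r\in\D$. The Hessian of $\phi$ in $(a,b)$ has determinant $-(48tb)^2-(48ta-4y)^2$. On the support of $r$ its modulus is comparable to $(|t|+|y|)^2$. Stationary phase gives $|W[r^t]|\le C_r(|t|+|y|)^{-1}$, uniformly in $(x,z)$. Therefore
$$\|W[r^t]\|_4^4\le C_r^2\,\|r\|^2\int(|t|+|y|)^{-2}\,dy\to0.\qedhere$$
\end{proof}

For $r\in\D$ let $q=re^{i\phi}$. By Lemma \ref{vekua} there are unique functions $n_\pm$ with $\db n_\pm=\pm q\,\overline{n_\pm}$ and $n_\pm\to1$ as $k\to\infty$. They are smooth and bounded, and so are their derivatives in $(x,y,z,t)$. Put $A=(n_++n_-)/2$ and $B=(n_+-n_-)/2$. Then
\begin{equation}\label{AB}
\db A=q\bar B,\qquad \db B=q\bar A .
\end{equation}
For large $k$ these functions are holomorphic, and
\begin{equation}\label{exp}
\begin{gathered}
A=1+\frac Dk+\cdots,\qquad B=\frac Qk+\frac{B_2}{k^2}+\cdots,\\
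Q=\frac1\pi\int q\bar A\,da\,db,\qquad D=\frac1\pi\int q\bar B\,da\,db .
\end{gathered}
\end{equation}
We write $Q[r]$ for the function $Q$ at $t=0$. At time $t$ it equals $Q[r^t]$.

\begin{TB}[{\cite[Theorems 1.2, 1.4 and 1.6]{NRT}}]
Let $r\in\D$. Then $Q[r]\in C(\R_y;L^2_{x,z})$,
\begin{equation*}
|Q[r](y)|\le C(\|r\|)\,\mathcal M\big(W[r](y)\big),\qquad \lim_{y\to-\infty}\|Q[r](y)-W[r](y)\|_{L^2}=0,
\end{equation*}
where $\mathcal M$ is the Hardy--Littlewood maximal operator in $(x,z)$.
\end{TB}

To compare with \cite{NRT}, let $s=re^{-4iaby}$. Their scattering transform and Fourier transform are $\mathcal Ss(-iw)=-i\,\overline{Q[r]}$ and $\hat s(-iw)=iW[r]$. Both transforms commute with rotations, up to the same unimodular factor. The rotation of $k$ by $\pi/4$ turns $e^{-4iaby}$ into their time factor $e^{2i\tau(k^2+\bar k^2)}$ with $\tau=-y/2$.

\section{Proof of Theorem \ref{th.1}}

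Here is the plan. For $r\in\D$, the function
\begin{equation}\label{defu}
u=2\,\p_x(Q+D)\big|_{z=0}
\end{equation}
solves KPII, while $Q$ solves a Davey--Stewartson equation in $(x,z)$ with time $y$. Lemma \ref{flux} then extends $r\mapsto u(0)$ to a map $\I:H\to X$. Its nonlinear part is controlled by $\|Q\|_4$, which tends to zero along the flow. It remains to prove that $\I$ is onto. For this we show that $\I$ is symplectic, which controls $(d\I)^{-1}$, and that $\|r\|$ is bounded in terms of $\|\I(r)\|_X$. Finally we take $\Omega=\I\circ\cL^{-1}$.

\step{Step 1: the auxiliary equation.}

Let $r\in\D$. Call a pair $(f,g)$ \emph{admissible} if $\db f=q\bar g$ and $\db g=q\bar f$. Applying Lemma \ref{vekua} to $f\pm g$, we see that an admissible pair which tends to zero as $k\to\infty$ vanishes identically.

If $(f,g)$ is admissible, so are $(g,f)$ and $(\gamma f,\bar\gamma g)$ for any $\gamma$ independent of $k$. For $j\in\{x,y,z,t\}$ put $\nabla_j=\p_j+\p_j\theta$. Since $\p_jq=(\overline{\p_j\theta}-\p_j\theta)q$, the pair $(\nabla_jf,\nabla_jg)$ is admissible too.

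Note that $\frac12(\nabla_x-i\nabla_z)=\p_{\bar w}$ and $\frac12(\nabla_x+i\nabla_z)=\p_w+k$. Hence the pair
$$(\p_{\bar w}A,\ (\p_w+k)B)-(\bar QB,\ QA)$$
is admissible. It tends to zero by \eqref{exp}, so it vanishes. The coefficients of $1/k$ give
\begin{equation}\label{D}
\p_{\bar w}D=|Q|^2,\qquad B_2=QD-\p_wQ .
\end{equation}

Next let
$$\Lambda=\nabla_y-\tfrac12(\nabla_x^2-\nabla_z^2)=\p_y-2k\p_w-\p_w^2-\p_{\bar w}^2 .$$
In the same way,
$$(\Lambda A,\Lambda B)+2\big((\p_wD)A,\ \overline{\p_wD}\,B\big)+2\big(\overline{\p_wQ}\,B,\ (\p_wQ)A\big)=0 .$$
The coefficient of $1/k$ in the second component is
$$\p_yQ-2\p_wB_2-\p_w^2Q-\p_{\bar w}^2Q+2\,\overline{\p_wD}\,Q+2D\,\p_wQ=0 .$$
Using \eqref{D} and $\p_w^2-\p_{\bar w}^2=i\p_x\p_z$, we arrive at
$$\p_yQ+i\p_x\p_zQ=4i\,Q\operatorname{Im}\p_wD.$$

For fixed $(y,t)$, the function $D$ is bounded and $|Q|^2\in L^1\cap L^\infty$. By \eqref{D} and Liouville's theorem, $D$ differs from the Cauchy transform of $|Q|^2$ by a constant. Thus
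\begin{equation}\label{DS}
\p_xD=\p_x\p_{\bar w}^{-1}|Q|^2,\qquad \p_yQ+i\p_x\p_zQ=N(Q).
\end{equation}
Theorem B and the maximal inequality now give
\begin{equation}\label{duh}
\|Q[r]\|_4\le C(\|r\|)\,\|W[r]\|_4,\qquad Q[r]=W[r]+\K N(Q[r]).
\end{equation}

\step{Step 2: the map $\I$.}

By \eqref{str}, \eqref{duh} and Lemma \ref{volterra}, the map $r\mapsto Q[r]\in L^4$ is Lipschitz on bounded subsets of $\D$. It therefore extends to $H$, and \eqref{duh} persists.

Lemma \ref{volterra} also shows that the integral equation in \eqref{duh} has only one solution in $L^4$, and that its linearization is invertible. By the implicit function theorem, $r\mapsto Q[r]$ is real analytic. Differentiating the equation repeatedly and using Lemma \ref{volterra} each time, we see that every derivative of this map is bounded on bounded sets.

Define
\begin{equation}\label{I}
\I(r)=\cL r+\mathcal N(r),\qquad \mathcal N(r)=2\,\mathcal TN(Q[r])+2\,\mathcal P|Q[r]|^2 .
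\end{equation}
By Lemma \ref{flux}, $\I:H\to X_\C$ is real analytic, and all its derivatives are bounded on bounded sets. Moreover, for $\|r\|\le R$,
$$\|\mathcal N(r)\|_X+\|d\mathcal N(r)\|_{H\to X_\C}\le C(R)\,\|Q[r]\|_4 .$$
In particular $\I(0)=0$ and $d\I(0)=\cL$. By \eqref{duh} and Lemma \ref{decay},
\begin{equation}\label{small}
\lim_{t\to\pm\infty}\Big(\|\mathcal N(r^t)\|_X+\|d\mathcal N(r^t)\|_{H\to X_\C}\Big)=0\qquad\text{for every }r\in H .
\end{equation}

For $r\in\D$, \eqref{DS} and \eqref{duh} show that the function \eqref{defu} is $u(t)=\I(r^t)$. Here we use the continuity in $z$ from Lemma \ref{flux} to identify $\mathcal T$ and $\mathcal P$ with the classical restrictions.

\step{Step 3: $\I(r^t)$ solves the KPII equation.}

Let $r\in\D$. From now on $z=0$, and we write
$$m=n_+=1+m_1/k+m_2/k^2+\cdots,\qquad m_1=Q+D .$$
Since $q(\bar k)=\overline{q(k)}$, uniqueness gives $m(\bar k)=\overline{m(k)}$. So the $m_j$ are real, and so is $u=2\p_xm_1$. By density, $\I$ maps $H$ into $X$.

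The equation $\db f=q\bar f$ is preserved by $\nabla_x,\nabla_y,\nabla_t$ and by real factors independent of $k$. The function $(\nabla_y-\nabla_x^2+u)m$ solves it and tends to zero as $k\to\infty$. Hence
\begin{equation}\label{heat}
\p_ym-\p_x^2m-2k\,\p_xm+um=0 .
\end{equation}
In particular $2\p_xm_2=\p_ym_1-\p_x^2m_1+um_1$. Put $v=2\p_ym_1$, so that $\p_xv=\p_yu$. The last identity shows that
$$(\nabla_t+4\nabla_x^3-6u\nabla_x-3\p_xu-3v)m$$
tends to zero as $k\to\infty$, so it vanishes as well. Thus $\psi=e^\theta m$ satisfies
$$\p_y\psi=\p_x^2\psi-u\psi,\qquad \p_t\psi=-4\p_x^3\psi+6u\,\p_x\psi+3(\p_xu+v)\psi .$$
Since $\psi\neq0$ for large $k$, the equality of the mixed derivatives gives
\begin{equation}\label{KP2}
\p_tu+\p_x^3u+3\p_yv-6u\,\p_xu=0 .
\end{equation}

We also need the behavior of $m$ for large $\rho=1+|x|+|y|$. For use in Step 4, we allow $r$ to be replaced by $r+\epsilon h$, with $h\in\D$ and $|\epsilon|\le1$. Let $K\subset\C\setminus\R$ be a compact set containing the supports. We write $O(\rho^{-j})$ for a function which, together with each of its derivatives in $(x,y,t,\epsilon)$, is bounded by a multiple of $\rho^{-j}$, uniformly in $k$ and for $t$ in a bounded set.

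Let $\zeta=\db(i\phi)=x+2\bar ky-12\bar k^2t$. For large $\rho$, $|\zeta|$ is comparable to $\rho$ on $K$. Define
$$g=\frac r\zeta,\qquad p=\db^{-1}\Big(\frac{|r|^2}{\bar\zeta}\Big),\qquad \tilde g=\frac{r\bar p-\db g}{\zeta},\qquad m^0=1+p+e^{i\phi}(g+\tilde g).$$
Then $g,p=O(\rho^{-1})$ and $\tilde g=O(\rho^{-2})$, and the same holds for their derivatives in $k$. A direct computation gives
$$\db m^0-q\,\overline{m^0}=e^{i\phi}\,\db\tilde g-r\,\overline{\tilde g}=O(\rho^{-2}),$$
and this function is supported in $K$. By Lemma \ref{vekua}, $m-m^0=O(\rho^{-2})$. Outside $K$ we have $m^0=1+p$. Therefore
\begin{equation}\label{tail}
\begin{gathered}
m_1=\frac1\pi\int\frac{|r|^2}{\bar\zeta}\,da\,db+O(\rho^{-2}),\\
m(\lambda)=1+p(\lambda)+O(\rho^{-2})\quad\text{for }\lambda\in\R .
\end{gathered}
\end{equation}
A derivative in $x$ or $y$ of $1/\bar\zeta$ is $O(\rho^{-2})$. Consequently
\begin{equation}\label{tail2}
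u,\ v,\ \p_xm(\lambda),\ \p_ym(\lambda)=O(\rho^{-2}),\qquad m(\lambda)-1=O(\rho^{-1}).
\end{equation}

In particular $u$ and $v$ are smooth functions of $(t,\epsilon)$ with values in every $H^j(\R^2)$. So \eqref{KP2} can be written as
\begin{equation}\label{int}
V(-t)u(t)=u(0)+3\int_0^tV(-t')\,\p_x(u^2)(t')\,dt' .
\end{equation}
The integrand is continuous in $X$, because $\|\p_xf\|_X\le\|f\|_{H^1}$.

The space $\dot Z^{-1/2}$ of \cite{HHK} is an $\ell^2$ sum of dyadic $U^2$ spaces, and the $U^2$ norm is controlled by the total variation. By \eqref{int} and Minkowski's inequality, $u$ belongs to $\dot Z^{-1/2}$ on every bounded interval. Hence $u$ is a global solution.

Now let $r\in H$ and choose $r_n\in\D$ with $r_n\to r$. Then $\I(r_n^t)\to\I(r^t)$ in $X$, uniformly in $t$. The continuous dependence in Theorem A, applied at each time $t_0$, shows that
\begin{equation}\label{sol}
t\mapsto\I(r^t)\quad\text{is a global solution of \eqref{KP} for every }r\in H .
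\end{equation}

\step{Step 4: the differential of $\I$.}

Let $r,h_1,h_2\in\D$, $u(t)=\I(r^t)$ and $\delta_j(t)=d\I(r^t)h_j^t$. By Step 3 we may differentiate \eqref{int} in $\epsilon$. This shows that $\delta_j\in C(\R;X\cap H^2)$, and that in $X$
$$\frac d{dt}V(-t)\delta_j=6V(-t)\,\p_x(u\delta_j).$$
Since $V(t)$ preserves $\sigma$,
$$\frac d{dt}\sigma(\delta_1,\delta_2)=6\int u\delta_1\delta_2\,dx\,dy-6\int\delta_1u\delta_2\,dx\,dy=0 .$$
Letting $t\to\infty$ and using \eqref{L} and \eqref{small}, we obtain
\begin{equation}\label{symp}
\sigma\big(d\I(r)h_1,\,d\I(r)h_2\big)=\sigma(\cL h_1,\cL h_2).
\end{equation}
By continuity, \eqref{symp} holds for all $r,h_1,h_2\in H$.

We have $\|f\|_X=\sup\{\sigma(f,g):\|g\|_X=1\}$. So \eqref{symp} and the bound on $d\I$ from Step 2 imply $\|h\|\le C(\|r\|)\,\|d\I(r)h\|_X$. The operators $d\I(sr)$, $0\le s\le1$, are thus uniformly bounded below. They depend continuously on $s$, and $d\I(0)=\cL$ is invertible. By the method of continuity, $d\I(r)$ is invertible and
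\begin{equation}\label{inv}
\|d\I(r)^{-1}\|_{X\to H}\le C(\|r\|).
\end{equation}

\step{Step 5: the a priori bound.}

We claim that
\begin{equation}\label{apriori}
\|r\|\le c\,\|u\|_X\,e^{c\|u\|_X^2},\qquad u=\I(r).
\end{equation}
By continuity it suffices to consider $r\in\D$. Fix $t=0$ and $\lambda\in\R$, and define the real functions
$$u_\lambda(x,y)=u(x-2\lambda y,y),\qquad \mu(x,y)=m(\lambda;x-2\lambda y,y)-1 .$$
Then $\|u_\lambda\|_X=\|u\|_X$, and \eqref{heat} becomes
\begin{equation}\label{mu}
\p_y\mu-\p_x^2\mu=-u_\lambda-u_\lambda\mu .
\end{equation}

\emph{An identity for $\|r\|$.} Integrate \eqref{mu} over $|x|\le R$, $|y|\le L$, and let $L\to\infty$. By \eqref{tail2}, the left side contributes $O(1/R)$. Put $\kappa=k-\lambda$. By \eqref{tail} and $u=2\p_xm_1$, the integral of $u_\lambda$ tends to
\begin{equation*}
\frac2\pi\int|r|^2\int_\R\Big(\frac1{R+2\kappa y}-\frac1{-R+2\kappa y}\Big)dy\,da\,db+O(1/R).
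\end{equation*}
The inner integral equals
$$\int_\R\frac{ds}{1-\kappa^2s^2}=\frac{i\pi\sgn b}{\kappa},$$
whose real part is $\pi|b|/|\kappa|^2$. Since $u_\lambda\mu=O(\rho^{-3})$ is integrable, we can take real parts and let $R\to\infty$. This gives
\begin{equation*}
M(\lambda):=-\int u_\lambda\mu\,dx\,dy=2\int\frac{|b|\,|r(k)|^2}{|k-\lambda|^2}\,da\,db .
\end{equation*}
Hence
\begin{equation}\label{trace}
\int_\R M(\lambda)\,d\lambda=2\pi\|r\|^2 .
\end{equation}

\emph{An upper bound for $M(\lambda)$.} For functions of $x$ put $[f]=\|\widehat f\|_{L^1}+\|f\|_{\dot H^{1/2}}$. Young's inequality and a splitting of frequencies give
\begin{equation}\label{GN}
\begin{gathered}
\|fg\|_{\dot H^{1/2}}\le c[f][g],\\
[f]\le c\|f\|_{L^2}^{1/2}\|f'\|_{L^2}^{1/2},\qquad [f]\le c\|f\|_{\dot H^{1/3}}^{3/4}\|f'\|_{L^2}^{1/4}.
\end{gathered}
\end{equation}
For functions of $(x,y)$ put
$$\tn f^2=\|\p_xf\|_{L^2(\R^2)}^2+\Big(\int[f(\cdot,y)]^4\,dy\Big)^{1/2}.$$
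Let $\gamma(y)=\|u_\lambda(\cdot,y)\|_{\dot H^{-1/2}}$, so that $\|\gamma\|_{L^2}=\|u\|_X$.

By \eqref{tail2}, $\|\mu(\cdot,y)\|_{L^2}\to0$ as $y\to\pm\infty$. Multiplying \eqref{mu} by $\mu$ and integrating, we get
\begin{equation}\label{M}
M(\lambda)=\int(\p_x\mu)^2\,dx\,dy+\int u_\lambda\mu^2\,dx\,dy\le c(1+\|u\|_X)\,\tn\mu^2 .
\end{equation}

We compare $-\mu$ with the linear solution
$$\ell(y)=\int_{-\infty}^ye^{(y-y')\p_x^2}u_\lambda(y')\,dy'.$$
The integral converges in every $H^j(\R)$, because $\|u_\lambda(\cdot,y)\|_{H^j}=O(|y|^{-3/2})$. In both variables, $\widehat\ell(\xi,\eta)=\widehat u(\xi,\eta+2\lambda\xi)/(\xi^2+i\eta)$. Let
\begin{equation*}
E(\lambda)=\int|\xi|^{2/3}(\xi^4+\eta^2)^{1/3}|\widehat\ell|^2\,d\xi\,d\eta=\int\frac{|\xi|^{2/3}\,|\widehat u(\xi,\eta)|^2}{\big(\xi^4+(\eta-2\lambda\xi)^2\big)^{2/3}}\,d\xi\,d\eta .
\end{equation*}
The substitution $\eta-2\lambda\xi=\xi^2s$ in the $\lambda$ integral shows that
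\begin{equation}\label{E}
\int_\R E(\lambda)\,d\lambda=c\|u\|_X^2 .
\end{equation}
Clearly $\|\p_x\ell\|_{L^2}^2\le E(\lambda)$. The Sobolev inequality $\dot H^{1/3}(\R_y)\subset L^6(\R_y)$ and Minkowski's inequality give $\|\ell\|_{L^6_y\dot H^{1/3}_x}^2\le cE(\lambda)$. By the last inequality in \eqref{GN} and H\"older's inequality,
$$\tn\ell^2\le cE(\lambda).$$

The function $\nu=\mu+\ell$ solves $\p_y\nu-\p_x^2\nu=-u_\lambda(\nu-\ell)$, and it tends to $0$ in $L^2_x$ as $y\to-\infty$. By \eqref{GN},
\begin{align*}
\frac12\frac d{dy}\|\nu\|_{L^2_x}^2+\|\p_x\nu\|_{L^2_x}^2&\le c\gamma\big([\nu]^2+[\ell]^2\big)\\
&\le\frac12\|\p_x\nu\|_{L^2_x}^2+c\gamma^2\|\nu\|_{L^2_x}^2+c\gamma[\ell]^2 .
\end{align*}
We have $\int\gamma[\ell]^2dy\le\|u\|_X\tn\ell^2$. So Gronwall's lemma and the second inequality in \eqref{GN} yield
$$\tn\nu^2\le c\Big(\sup_y\|\nu\|_{L^2_x}^2+\|\p_x\nu\|_{L^2(\R^2)}^2\Big)\le c\,e^{c\|u\|_X^2}E(\lambda).$$
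Together with \eqref{M}, this gives $M(\lambda)\le ce^{c\|u\|_X^2}E(\lambda)$. We integrate in $\lambda$ and use \eqref{trace} and \eqref{E}. This proves \eqref{apriori}.

\step{Step 6: conclusion.}

\emph{$\I$ is onto.} Given $u_0\in X$, solve the differential equation
$$r'(s)=d\I(r(s))^{-1}u_0,\qquad r(0)=0,$$
in $H$. As long as the solution exists, $\I(r(s))=su_0$. For $s\le1$, \eqref{apriori} bounds $r(s)$, and then \eqref{inv} bounds $r'(s)$. Hence the solution extends to $s=1$, and $\I(r(1))=u_0$.

\emph{$\I$ is one to one.} If $\I(r)=\I(\tilde r)$, then $\I(r^t)=\I(\tilde r^t)$ for all $t$, by \eqref{sol} and uniqueness. By \eqref{L}, \eqref{I} and \eqref{small},
$$2\|r-\tilde r\|=\|\mathcal N(r^t)-\mathcal N(\tilde r^t)\|_X\to0 .$$

Now put $\Omega=\I\circ\cL^{-1}$. Part (a) follows from \eqref{L} and \eqref{sol}, and part (b) from \eqref{small}. By Step 2, $\Omega$ is real analytic and Lipschitz on bounded sets. By \eqref{inv} and the inverse function theorem, $\Omega^{-1}$ is real analytic. By \eqref{inv} and \eqref{apriori}, its differential is bounded on each ball, so it is Lipschitz there. Finally, \eqref{symp} says that $\Omega$ preserves $\sigma$, and \eqref{apriori} is \eqref{bound}. Theorem \ref{th.1} is proved.

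\begin{proof}[Proof of Corollary \ref{cor.2}]
Let $\tau_h$ be the translation by $h\in\R^2$. Multiplying $r\in\D$ by $e^{-i(2bh_1+4abh_2)}$ translates $q$, and hence both $\I(r)$ and $\cL r$, by $h$. By density, $\Omega$ commutes with $\tau_h$.

The hypothesis means that $h\mapsto\tau_hu_0$ is of class $C^n$ with values in $X$. The same is then true of $h\mapsto\tau_hu_\infty=\Omega^{-1}(\tau_hu_0)$. We differentiate the identity
$$\tau_hu(t)=\Omega\big(V(t)\tau_hu_\infty\big)$$
up to $n$ times at $h=0$. The group $V(t)$ is isometric, and by Step 2 the derivatives of $\Omega$ are bounded on bounded sets. So $\|\p^\beta u(t)\|_X$ is bounded uniformly in $t$ for $|\beta|\le n$. The bound in $H^{n-1}$ follows from $\|f\|_{L^2}^2\le\|f\|_X\|\p_xf\|_X$.
\end{proof}

\end{document}
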